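# Optimal two-phase partitions and antisymmetry for some semilinear elliptic equations on radial domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two half-disks minimize the sum of the first Dirichlet eigenvalues among all pairs of disjoint open subsets of a disk. The same holds for balls and shells in every dimension, with any Hénon weight. The minimizer is unique up to rotation and quantitatively stable. The proof rests on a trace inequality for solutions of $-\Delta u=w(au^+-bu^-)$ and uses no rearrangement. It also solves the problem in rectangular boxes, and it gives a short proof of the Friedland–Hayman inequality. The result extends to slightly superlinear equations.

## 1. Introduction

The equations studied here have the form
$$
-\Delta u=wf'(u),\qquad u|_{\partial\Omega}=0. \tag{1.1}
$$
Unless stated otherwise, $\Omega\subset\mathbb R^N$, $N\ge2$, is the unit ball or a shell $\{r_0<|x|<1\}$ with $r_0>0$, and $w=|x|^\alpha$ with $\alpha\ge0$. We ask whether the lowest sign-changing solutions must be antisymmetric.

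Rotational invariance alone forces only axial symmetry [2,3]. Arioli and Koch [1] found a radial weight on the disk for which the cubic equation has a solution of Morse index 2 with no symmetry beyond one reflection. For the weight $|x|^2$, on the other hand, the index-2 solution that they constructed is antisymmetric. So a proof of antisymmetry has to use some finer property of the weight.

Minimal sign-changing solutions come from partition problems. For a nonempty open set $D\subset\Omega$, define
$$
\Lambda_q(D)=\inf_{0\ne v\in H^1_0(D)}\frac{\int|\nabla v|^2}{\|v\|_q^2},\qquad \|v\|_q^q=\int w|v|^q .
$$
Then $\Lambda=\Lambda_2$ is the first Dirichlet eigenvalue. Let $H=\Omega\cap\{x_1>0\}$. Denote by $\lambda_1<\lambda_2<\lambda_3$ the three smallest distinct Dirichlet eigenvalues of $-\Delta u=\lambda wu$ in $\Omega$, and by $\mathcal V$ the eigenspace of $\lambda_2$. Our main result is the following.

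**Theorem 1.1.** *If $D_1,D_2\subset\Omega$ are nonempty, open and disjoint, then*
$$
\Lambda(D_1)+\Lambda(D_2)\ge2\Lambda(H)=2\lambda_2 . \tag{1.2}
$$
*Equality holds exactly when $(D_1,D_2)$ is a rotation of $(H,-H)$, up to sets of zero capacity. Moreover $\lambda_1+\lambda_3>2\lambda_2$, and if $v_j\ge0$ is a first eigenfunction of $D_j$ with $\|v_j\|_2=1$, then*
$$
\Lambda(D_1)+\Lambda(D_2)-2\lambda_2\ \ge\ \tfrac14(\lambda_1+\lambda_3-2\lambda_2)\,\min_{\varphi\in\mathcal V}\|v_1-v_2-\varphi\|_2^2 . \tag{1.3}
$$

Minimizing the sum in (1.2) is the two-phase case of the optimal partition problem of Conti, Terracini and Verzini [7] and of Caffarelli and Lin [8]. If the sum is replaced by the maximum, then the min-max principle shows that a nodal partition is optimal, in any domain. For the sum, that principle gives only the lower bound $\lambda_1+\lambda_2$. In fact, Helffer and Hoffmann-Ostenhof [9] showed that a nodal partition cannot minimize the sum unless its two phases have equal mass.

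The classical case with a known answer is the sphere, where it follows from the inequality of Friedland and Hayman [11]. There, symmetrization reduces the problem to an ordinary differential equation. In a ball, symmetrization leaves an unknown interface that may bend. For the disk and the square, the computations of Bogosel and Bonnaillie-Noël [10] indicate that nodal partitions are optimal. To our knowledge, no proof has been given in either case.

The Euler–Lagrange equation of this problem is (1.1) with $f'(u)=au^+-bu^-$, where $u^\pm=\max(\pm u,0)$; see [7]. Our next result concerns all solutions of this equation, whether or not they are minimizers.

**Theorem 1.2.** *Let $u\in H_0^1(\Omega)$ be a sign-changing solution of (1.1) with $f'(u)=au^+-bu^-$. Then $a+b\ge2\lambda_2$, with equality only if $u\in\mathcal V$. If $\|u^+\|_2=\|u^-\|_2$ and $a+b\le\lambda_1+\lambda_3$, then $u\in\mathcal V$.*

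In particular, the nontrivial part of the Fučík spectrum of $\Omega$ lies on or above the line $a+b=2\lambda_2$. The method does not need a continuous symmetry group, so it also covers the square.

**Theorem 1.3.** *Let $\Omega$ be a rectangular box and $w=1$. Then $\Lambda(D_1)+\Lambda(D_2)\ge2\lambda_2$ for all disjoint nonempty open sets $D_1,D_2\subset\Omega$. Equality holds exactly for the nodal partitions of second eigenfunctions, up to sets of zero capacity.*

Returning to radial domains, we obtain the following for superlinear exponents.

**Theorem 1.4.** *There exists $q_0>2$, depending on $\Omega$ and $\alpha$, such that*
$$
\Lambda_q(D_1)+\Lambda_q(D_2)\ge2\Lambda_q(H),\qquad 2<q<q_0,
$$
*for all disjoint nonempty open sets $D_1,D_2\subset\Omega$. For these $q$, every least energy sign-changing solution of (1.1) with $f'(u)=|u|^{q-2}u$ satisfies $u(-x)=-u(x)$.*

For $w=1$, the last assertion is due to Bonheure, Bouchez, Grumiau and Van Schaftingen [4] and to Grumiau and Troestler [5]. For large $q$ in the disk, it was proved by Chen, Li and Zhao [6]. The inequality in Theorem 1.4 is a stronger statement. We stress that $q_0$ comes from a compactness argument, and that our method does not reach the cubic equation of [1].

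All four theorems follow from one criterion. Suppose that the problem is invariant under an involution, here $x\mapsto-x$. Let $\varepsilon_1<\varepsilon_2$ be the two lowest eigenvalues on even functions, and let $\omega$ be the lowest eigenvalue on odd functions. We will show that the optimal pair is antisymmetric whenever
$$
\varepsilon_1+\varepsilon_2\ge2\omega . \tag{1.4}
$$
The idea is to symmetrize the two phases $u^+$ and $u^-$ separately. If $u$ is not odd, then the resulting functions span a plane of even functions. The trace of the Dirichlet form on this plane is at least $\varepsilon_1+\varepsilon_2$. It is also at most $a+b$, because both phases have the same flux through their interface. On radial domains, condition (1.4) expresses the convexity of the eigenvalues in the angular momentum. This is where the weight enters.

## 2. Even and odd functions

We work in a general setting, since the proof of (1.3) involves a nonlocal operator. Let $X$ be a $\sigma$-finite measure space, and let $L$ be a self-adjoint operator on the real space $L^2(X)$. We assume the following.

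- **(a)** $L$ is bounded below and has compact resolvent, and $e^{-tL}$ maps nonnegative functions to nonnegative functions.
- **(b)** The lowest eigenvalue $\varepsilon_1$ is simple, with a normalized eigenfunction $\phi>0$.
- **(c)** $L$ commutes with $Su=u\circ s$, where $s$ is a measure-preserving involution of $X$.

Denote by $E(\cdot,\cdot)$ the form of $L$ and by $\mathcal D$ its domain, and write $E(u)=E(u,u)$. By the criterion of Beurling and Deny [14, Theorem XIII.50], $u\in\mathcal D$ implies $u^\pm\in\mathcal D$.

The even and odd parts of $u$ are $u_e=\frac12(u+Su)$ and $u_o=\frac12(u-Su)$. By (b), the function $\phi$ is even. Let $\varepsilon_2>\varepsilon_1$ be the next eigenvalue on even functions, and let $\omega$ be the lowest eigenvalue on odd functions. We assume that both exist.

In our main application, $L^2(X)=L^2(\Omega,w\,dx)$, $\mathcal D=H_0^1(\Omega)$, $E(u)=\int|\nabla u|^2$ and $s(x)=-x$. Properties (a)–(c) are standard in this case.

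For a two-dimensional subspace $\mathcal W\subset\mathcal D$, define
$$
\operatorname{tr}\mathcal W=E(\psi_1)+E(\psi_2),
$$
where $\psi_1,\psi_2$ is any orthonormal basis of $\mathcal W$. This is the trace of the operator that represents $E$ on $\mathcal W$. Hence, if $f,g$ is any basis and $f^*,g^*\in\mathcal W$ is its dual basis, then
$$
\operatorname{tr}\mathcal W=E(f,f^*)+E(g,g^*). \tag{2.1}
$$

The following is a case of Ky Fan's inequality [16].

**Lemma 2.1.** *If $\mathcal W$ consists of even functions, then $\operatorname{tr}\mathcal W\ge\varepsilon_1+\varepsilon_2$. Equality implies $\phi\in\mathcal W$.*

**Proof.** By the spectral theorem,
$$
E(\psi_j)\ge\varepsilon_2-(\varepsilon_2-\varepsilon_1)\langle\psi_j,\phi\rangle^2 .
$$
Add these two inequalities. The sum $\langle\psi_1,\phi\rangle^2+\langle\psi_2,\phi\rangle^2$ is at most $1$, with equality only if $\phi\in\mathcal W$. ∎

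We also need a form of Kato's inequality; compare [15].

**Lemma 2.2.** *Assume that $Lu=au^+-bu^-$. Then, for $\psi\in\mathcal D$,*
$$
K(\psi):=a\langle u^+,\psi\rangle-E(u^+,\psi)=b\langle u^-,\psi\rangle-E(u^-,\psi), \tag{2.2}
$$
*and $K(\psi)\ge0$ whenever $\psi\ge0$.*

**Proof.** The identity (2.2) is the weak form of the equation. Since $u$ belongs to the domain of $L$, we have
$$
e^{-tL}u=(1-ta)u^+-(1-tb)u^-+t\rho_t,
$$
where $\|\rho_t\|\to0$ as $t\downarrow0$. Positivity of the semigroup gives, for small $t>0$,
$$
e^{-tL}u^+\ge(e^{-tL}u)^+\ge(1-ta)u^+-t|\rho_t| .
$$
Thus, for $\psi\ge0$,
$$
E(u^+,\psi)=\lim_{t\downarrow0}t^{-1}\langle u^+-e^{-tL}u^+,\psi\rangle\le a\langle u^+,\psi\rangle. \qquad ∎
$$

For the Laplacian, $K$ is the flux of $\nabla u$ through the nodal set.

## 3. Two-phase solutions

The next lemma is the central step.

**Lemma 3.1.** *Assume that $Lu=au^+-bu^-$ and $\|u^+\|=\|u^-\|>0$. Then either $u$ is odd and $a=b$, or else $a+b>\varepsilon_1+\varepsilon_2$.*

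**Proof.** Normalize $\|u^\pm\|=1$, and consider the nonnegative even functions
$$
f=u^++Su^+,\qquad g=u^-+Su^- .
$$
Set $F=\|f\|^2$, $G=\|g\|^2$ and $P=\langle f,g\rangle$. Using $u^+u^-=0$, we find
$$
F=2+2\langle u^+,Su^+\rangle\ge2,\qquad
G=2+2\langle u^-,Su^-\rangle\ge2,\qquad
0\le P=2\langle u^+,Su^-\rangle\le2 .
$$
If $P=2$, then $u^+=Su^-$, so $u$ is odd. In this case $Lu$ is odd as well, and this forces $a=b$.

Assume now that $P<2$. Then $FG>P^2$, so $f$ and $g$ span a plane $\mathcal W$. Its dual basis is
$$
f^*=\frac{Gf-Pg}{FG-P^2},\qquad g^*=\frac{Fg-Pf}{FG-P^2}.
$$
Neither function need have a sign. But their sum
$$
f^*+g^*=\frac{(G-P)f+(F-P)g}{FG-P^2} \tag{3.1}
$$
is a combination of $f$ and $g$ with positive coefficients.

For every even $\psi\in\mathcal D$, equation (2.2) gives
$$
E(f,\psi)=a\langle f,\psi\rangle-2K(\psi),\qquad E(g,\psi)=b\langle g,\psi\rangle-2K(\psi).
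$$
The same functional $K$ appears in both identities. So by (2.1), (3.1) and Lemmas 2.1 and 2.2,
$$
\varepsilon_1+\varepsilon_2\le\operatorname{tr}\mathcal W=a+b-2K(f^*+g^*)\le a+b .
$$

Suppose that equality holds throughout. Then $\phi\in\mathcal W$, and $K(f)=K(g)=0$ by (3.1). Hence $K(\phi)=0$. On the other hand,
$$
K(\phi)=(a-\varepsilon_1)\langle u^+,\phi\rangle=(b-\varepsilon_1)\langle u^-,\phi\rangle,
$$
and both inner products are positive. It follows that $a+b=2\varepsilon_1<\varepsilon_1+\varepsilon_2$, a contradiction. ∎

Let $\bar\varepsilon=\frac12(\varepsilon_1+\varepsilon_2)$.

**Theorem 3.2.** *Assume (a)–(c) and $\omega\le\bar\varepsilon$. Then every $u\in\mathcal D$ with $\|u^+\|=\|u^-\|$ satisfies*
$$
E(u)\ge\omega\|u_o\|^2+\bar\varepsilon\,\|u_e\|^2\ge\omega\|u\|^2 . \tag{3.2}
$$
*If $E(u)=\omega\|u\|^2$, then $u$ is odd and $Lu=\omega u$.*

**Proof.** We minimize $E$ on the set
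$$
\mathcal M=\{u\in\mathcal D:\ \|u^+\|=\|u^-\|=1\}.
$$
An odd eigenfunction for $\omega$ shows that the infimum is at most $2\omega$. A minimizer exists, since $\mathcal D$ embeds compactly in $L^2(X)$.

The two constraints $\|u^\pm\|^2=1$ are of class $C^1$. Their gradients $2u^+$ and $-2u^-$ are linearly independent. So every minimizer satisfies $Lu=au^+-bu^-$ for some $a,b\in\mathbb R$. Testing with $u$ gives
$$
a+b=E(u)\le2\omega\le\varepsilon_1+\varepsilon_2 .
$$
By Lemma 3.1, $u$ is an odd eigenfunction, and its eigenvalue must be $\omega$. This proves that $E(u)\ge\omega\|u\|^2$ whenever $\|u^+\|=\|u^-\|$, together with the claim about equality.

To obtain the first inequality in (3.2), let $\delta=\bar\varepsilon-\omega\ge0$ and consider
$$
L'=L-\tfrac12\delta(1+S).
$$
The semigroup $e^{-tL'}=e^{t\delta/2}e^{t\delta S/2}e^{-tL}$ preserves positivity. Passing from $L$ to $L'$ lowers the even eigenvalues by $\delta$ and leaves the odd ones unchanged. Hence $L'$ satisfies (a)–(c), with $\bar\varepsilon'=\omega'=\omega$. Applying the result just proved to $L'$, we get
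$$
E(u)-\delta\|u_e\|^2\ge\omega\|u\|^2 . \qquad ∎
$$

**Remark.** The hypothesis $\omega\le\bar\varepsilon$ cannot be weakened in this generality. Let $X=\{-1,0,1\}$ with masses $m,\,1-2m,\,m$, and let
$$
E(u)=(u_1-u_0)^2+(u_0-u_{-1})^2 .
$$
Then $\varepsilon_1=0$, $\varepsilon_2=1/(m(1-2m))$ and $\omega=1/m$. So the hypothesis means $m\ge1/4$. For small $t>0$ and $4m\tau=(1-2m)t^2$, the function $u=(-1+\tau,\,-t,\,1+\tau)$ has $\|u^+\|=\|u^-\|$, and
$$
E(u)-\omega\|u\|^2=(4-1/m)t^2+O(t^3).
$$
This is negative for small $t$ if $m<1/4$.

## 4. Main steps in the proof

It remains to verify condition (1.4). For radial domains we use the following lemma, which is proved in Section 5.

**Lemma 4.1.** *Let $\Omega$ be a ball or a shell, and let $w=|x|^\alpha$ with $\alpha\ge0$. Then $\mathcal V$ consists of the functions $R(|x|)\,\xi\cdot x$, with $\xi\in\mathbb R^N$, for a fixed function $R>0$. Furthermore,*
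$$
\varepsilon_1=\lambda_1,\qquad\omega=\lambda_2,\qquad\varepsilon_2=\lambda_3,\qquad\lambda_1+\lambda_3>2\lambda_2 .
$$

**Proof of Theorem 1.1.** The function $R(|x|)x_1$ is positive in $H$ and vanishes on $\partial H$, so $\Lambda(H)=\lambda_2$. Let $u=v_1-v_2$. Then $\|u^\pm\|_2=1$, and
$$
d:=\Lambda(D_1)+\Lambda(D_2)-2\lambda_2=E(u)-\lambda_2\|u\|_2^2 .
$$
Set $\delta=\frac12(\lambda_1+\lambda_3)-\lambda_2>0$. By Theorem 3.2 we have $d\ge\delta\|u_e\|_2^2$, which proves (1.2).

Now write $u=c\phi+\varphi+v$, where $\varphi\in\mathcal V$ and $v$ is orthogonal to $\phi$ and to $\mathcal V$. Since $\phi$ is even, $c^2\le\|u_e\|_2^2\le d/\delta$. By the spectral theorem,
$$
(\lambda_3-\lambda_2)\|v\|_2^2\le d+(\lambda_2-\lambda_1)c^2\le\frac d\delta\cdot\frac{\lambda_3-\lambda_1}2\le\frac d\delta\,(\lambda_3-\lambda_2).
$$
Therefore $\|u-\varphi\|_2^2=c^2+\|v\|_2^2\le2d/\delta$. This is (1.3).

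If $d=0$, then $u\in\mathcal V$. After a rotation, $v_1>0$ in $H$ and $v_2>0$ in $-H$. A function in $H_0^1(D_j)$ vanishes quasi-everywhere outside $D_j$. So $H\setminus D_1$ and $(-H)\setminus D_2$ have zero capacity. Since $D_1$ and $D_2$ are open and disjoint, it follows that $D_1\subset H$ and $D_2\subset-H$. Conversely, removing a set of zero capacity does not change $\Lambda$. ∎

**Proof of Theorem 1.2.** Testing the equation with $u^\pm$ shows that $u^+$ and $u^-$ have Rayleigh quotients $a$ and $b$. Apply Theorem 3.2 to
$$
\tilde u=u^+/\|u^+\|_2-u^-/\|u^-\|_2 .
$$
This gives $a+b=E(\tilde u)\ge2\lambda_2$. If equality holds, then $\tilde u\in\mathcal V$. In that case $a=b=\lambda_2$, and so $u\in\mathcal V$.

Under the assumptions of the last claim, Lemma 3.1 shows that $u$ is an odd eigenfunction. Its eigenvalue is at most $\frac12(\lambda_1+\lambda_3)<\lambda_3$, so it equals $\lambda_2$. ∎

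**Proof of Theorem 1.3.** Center the box at the origin, and let $\pi/\sqrt{c_j}$ be its side lengths, with $c_1\le\dots\le c_N$. The eigenvalues are $\sum_jk_j^2c_j$, with integers $k_j\ge1$. The corresponding eigenfunction is even under $x\mapsto-x$ exactly when $\sum_j(k_j-1)$ is even. Hence
$$
\omega=\lambda_2=\varepsilon_1+3c_1,\qquad
\varepsilon_2=\varepsilon_1+\min(8c_1,\,3c_1+3c_2)\ge\varepsilon_1+6c_1 .
$$
So (1.4) holds, and we can apply Theorem 3.2 to $v_1-v_2$. The case of equality is treated as in Theorem 1.1. ∎

The same argument gives the inequality of Friedland and Hayman [11], on which the monotonicity formula of Alt, Caffarelli and Friedman [12] is based. The passage to Gauss space used below is due to Beckner, Kenig and Pipher; see [13]. Theorem 3.2 replaces the symmetrization step in their argument.

**Corollary 4.2** [11]. *Let $U_1,U_2$ be disjoint nonempty open subsets of $S^{N-1}$. Write their first Dirichlet eigenvalues as $\gamma_j(\gamma_j+N-2)$, with $\gamma_j>0$. Then $\gamma_1+\gamma_2\ge2$.*

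**Proof.** Take $L=-\Delta+x\cdot\nabla$ on $L^2(\mathbb R^N,e^{-|x|^2/2}dx)$. Its eigenfunctions are the Hermite polynomials, so $\varepsilon_1=0$, $\omega=1$ and $\varepsilon_2=2$.

Let $v_j\ge0$ be the extension of a first eigenfunction of $U_j$ that is homogeneous of degree $\gamma_j$, normalized by $\|v_j\|=1$. An integration by parts in $r=|x|$ gives
$$
\int_0^\infty r^{2\gamma_j+N-1}e^{-r^2/2}\,dr=(2\gamma_j+N-2)\int_0^\infty r^{2\gamma_j+N-3}e^{-r^2/2}\,dr ,
$$
and thus $E(v_j)=\gamma_j$. Now apply Theorem 3.2 to $v_1-v_2$. ∎

## 5. Radial eigenvalues

Here we prove Lemma 4.1. Let $\beta=1+\alpha/2$ and $t=\beta\log r$, and let $Y$ be a spherical harmonic of degree $\ell$. The function $r^{-(N-2)/2}\psi(t)Y$ is an eigenfunction with eigenvalue $\beta^2\kappa$ precisely when
$$
-\psi''+\nu^2\psi=\kappa e^{2t}\psi\quad\text{on }I=(t_0,0),\qquad \nu=\frac{\ell+(N-2)/2}{\beta}, \tag{5.1}
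$$
with the following boundary conditions. For a shell, $t_0=\beta\log r_0$ and $\psi(t_0)=\psi(0)=0$. For the ball, $t_0=-\infty$, $\psi(0)=0$, and $\psi$ is a multiple of $J_\nu(\sqrt\kappa\,e^t)$.

We regard $\nu\ge0$ as a real parameter and denote the lowest eigenvalue of (5.1) by $\kappa(\nu)$. By the min-max principle, every eigenvalue is strictly increasing in $\nu$.

**Lemma 5.1.** *The second eigenvalue of (5.1) is larger than $\kappa(\nu+2)$.*

**Proof.** Let $\kappa$ be the second eigenvalue. In the variable $z=\sqrt\kappa\,e^t$, its eigenfunction is a solution $C$ of Bessel's equation of order $\nu$. By the recurrence relations,
$$
\tilde C=\frac{2(\nu+1)}z\Bigl(\frac\nu zC-C'\Bigr)-C
$$
solves Bessel's equation of order $\nu+2$. Its sign alternates along the positive zeros of $C$.

For a shell, $C$ has three zeros in the closed interval, so $\tilde C$ has two zeros in its interior. For the ball, $\tilde C$ is a multiple of $J_{\nu+2}$ and has an interior zero. In either case, $\kappa$ is an eigenvalue of the problem of order $\nu+2$ on a proper subinterval of $I$. The claim follows by domain monotonicity. ∎

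For the ball, the next lemma is the convexity of $j_{\nu,1}^2$ proved by Elbert and Laforgia [17]. The proof below also covers shells.

**Lemma 5.2.** *If $\nu\ge0$ and $h>0$, then $\kappa(\nu)+\kappa(\nu+2h)>2\kappa(\nu+h)$.*

**Proof.** Let $\psi>0$ be a first eigenfunction of (5.1). We first show that
$$
\zeta=e^{-2t}(\nu-\psi'/\psi)
$$
is strictly increasing. From (5.1) we get
$$
\zeta'=\kappa-(2\nu+2)\zeta+e^{2t}\zeta^2,\qquad
(e^{2t}\psi^2\zeta')'=2e^{4t}\psi^2\zeta^2 .
$$
For a shell, $e^{2t}\psi^2\zeta'$ tends to $\psi'(t_0)^2>0$ as $t\to t_0$. For the ball it tends to $0$, while $\zeta\to\kappa/(2\nu+2)\ne0$. In both cases we conclude that $\zeta'>0$ on $I$.

For $j=0,1,2$, let $\psi_j>0$, $\kappa_j$ and $\zeta_j$ correspond to the order $\nu+jh$. Define
$$
y=\psi_2'/\psi_2-\psi_0'/\psi_0 .
$$
We claim that $0<y<2h$. A direct computation gives
$$
(\psi_0\psi_2\,y)'=\bigl[4h(\nu+h)-(\kappa_2-\kappa_0)e^{2t}\bigr]\psi_0\psi_2 ,
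$$
$$
\bigl(\psi_0\psi_2\,(y-2h)\bigr)'=e^{2t}\bigl[2h(\zeta_0+\zeta_2)-(\kappa_2-\kappa_0)\bigr]\psi_0\psi_2 .
$$
Both functions being differentiated vanish at both ends of $I$. The first bracket is strictly decreasing, so $\psi_0\psi_2\,y>0$. The second bracket is strictly increasing, so $\psi_0\psi_2(y-2h)<0$. This proves the claim.

The geometric mean $\chi=\sqrt{\psi_0\psi_2}$ satisfies
$$
-\chi''+(\nu+h)^2\chi=\tfrac12(\kappa_0+\kappa_2)e^{2t}\chi-\bigl(h^2-\tfrac14y^2\bigr)\chi<\tfrac12(\kappa_0+\kappa_2)e^{2t}\chi .
$$
Multiply by $\psi_1$ and integrate by parts twice. There are no boundary terms, since $\chi$ and $\psi_1$ vanish to first order at finite endpoints and, for the ball, decay exponentially at $-\infty$ together with their derivatives. We obtain $\kappa_1<\frac12(\kappa_0+\kappa_2)$. ∎

**Proof of Lemma 4.1.** Let $h=1/\beta$ and $\nu_0=(N-2)/(2\beta)$. Since $\alpha\ge0$, we have $h\le1$. By Lemma 5.1, any eigenvalue of (5.1) that is not the lowest one for its degree $\ell$ exceeds $\kappa(\nu_0+2)\ge\kappa(\nu_0+2h)$. It follows that
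$$
\lambda_{\ell+1}=\beta^2\kappa(\nu_0+\ell h),\qquad\ell=0,1,2,
$$
and that the eigenfunctions for $\lambda_{\ell+1}$ have degree $\ell$. Their parity under $x\mapsto-x$ is $(-1)^\ell$. Finally, Lemma 5.2 gives $\lambda_1+\lambda_3>2\lambda_2$. ∎

**Remark.** Some condition on the weight is necessary. In the disk with $w=|x|^\alpha$ and $-2<\alpha\le-4/3$, we have $\Lambda(H)\ge\beta^2j_{3,1}^2>\beta^2j_{0,2}^2$. So the two nodal domains of the second radial eigenfunction give a smaller sum than two half-disks.

## 6. Superlinear exponents

We now prove Theorem 1.4. Fix a subcritical exponent $q_1>2$. For $2<q<q_1$, define
$$
c_q=\min\{E(u):\ u\in H^1_0(\Omega),\ \|u^+\|_q=\|u^-\|_q=1\},\qquad
\Theta_q=\inf_{0\ne v\ \mathrm{odd}}\frac{E(v)}{\|v\|_q^2}.
$$
The minimum is attained, by the compact Sobolev embedding. Every nonzero odd function is admissible for $c_q$ after normalization. So a minimizer $u$ satisfies
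$$
E(u)\le\Theta_q\|u\|_q^2 . \tag{6.1}
$$
Testing with a function in $\mathcal V$ shows that $\limsup_{q\to2}\Theta_q\le\lambda_2$.

**Lemma 6.1.** *If $q$ is sufficiently close to $2$, then every minimizer for $c_q$ is odd.*

**Proof.** Assume for contradiction that there are minimizers $u$ with $u_e\ne0$, along a sequence $q\downarrow2$. All limits below are taken along subsequences, weakly in $H^1_0$ and strongly in $L^{q_1}$.

By (6.1), we have $u\to\varphi$, where $\|\varphi^\pm\|_2=1$ and $E(\varphi)\le2\lambda_2$. Theorem 3.2 implies that $\varphi\in\mathcal V$. Thus $u_o\to\varphi$ and $u_e\to0$. Let $\psi$ be a limit of $u_e/\sqrt{E(u_e)}$. This function is even, and $E(\psi)\le1$.

For $q\ge2$, the inequality of Ball, Carlen and Lieb [18] states that
$$
\Bigl(\tfrac12\|f+g\|_q^q+\tfrac12\|f-g\|_q^q\Bigr)^{2/q}\le\|f\|_q^2+(q-1)\|g\|_q^2 .
$$
Since $\|u_o+u_e\|_q=\|u_o-u_e\|_q$, it yields
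$$
\|u\|_q^2\le\|u_o\|_q^2+(q-1)\|u_e\|_q^2 .
$$
We combine this with (6.1), using $E(u)=E(u_o)+E(u_e)$ and $E(u_o)\ge\Theta_q\|u_o\|_q^2$. The result is
$$
E(u_e)\le(q-1)\Theta_q\|u_e\|_q^2 .
$$
In the limit, $E(\psi)\le1\le\lambda_2\|\psi\|_2^2$. In particular, $\psi\ne0$.

The constraint says that $\int w|u|^{q-1}u=0$. The same identity holds for $-Su=u_o-u_e$. Subtracting the two, we find
$$
\int w\,u_e\int_{-1}^1|u_o+\tau u_e|^{q-1}\,d\tau\,dx=0 .
$$
The inner integral converges to $2|\varphi|$ in $L^2$. Dividing by $\sqrt{E(u_e)}$ and passing to the limit gives $\int w\psi|\varphi|=0$.

So $\psi$ and $|\varphi|$ are orthogonal even functions, each with Rayleigh quotient at most $\lambda_2$. Lemma 2.1 then gives $\lambda_1+\lambda_3\le2\lambda_2$, which contradicts Lemma 4.1. ∎

**Proof of Theorem 1.4.** Let $q$ be as in Lemma 6.1, and let $u$ be a minimizer for $c_q$. Rearrange $u$ on each sphere $|x|=r$, so that it becomes a nondecreasing function of $x_1$ there. This rearrangement preserves $H_0^1(\Omega)$ and the norms $\|u^\pm\|_q$, and it does not increase $E$; see [19].

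The rearranged function is again a minimizer, so it is odd. Being monotone in $x_1$ on each sphere, it is nonnegative in $H$ and nonpositive in $-H$. Therefore $c_q\ge2\Lambda_q(H)$. Odd reflection of a minimizer for $\Lambda_q(H)$ gives the reverse inequality. Since $\Lambda_q(D_1)+\Lambda_q(D_2)\ge c_q$, the first claim follows.

Finally, let $u$ be a least energy sign-changing solution, and let $R_\pm=E(u^\pm)/\|u^\pm\|_q^2$. The equation gives $R_\pm=\|u^\pm\|_q^{q-2}$, and the energy of $u$ is
$$
\Bigl(\frac12-\frac1q\Bigr)\Bigl(R_+^{q/(q-2)}+R_-^{q/(q-2)}\Bigr).
$$
Odd reflection of a ground state in $H$ produces a sign-changing solution with both quotients equal to $\Lambda_q(H)$. On the other hand, $R_++R_-\ge c_q=2\Lambda_q(H)$. By strict convexity of the power $q/(q-2)$, we must have $R_+=R_-=\Lambda_q(H)$. Hence $\|u^+\|_q=\|u^-\|_q$, and $u$ is a multiple of a minimizer for $c_q$. By Lemma 6.1, it is odd. ∎
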